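\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,url}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\W}{{\mathbb W}}
\newcommand{\vv}{{\mathbf v}}
\newcommand{\w}{{\mathbf w}}
\newcommand{\0}{{\mathbf 0}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\fL}{{\mathfrak L}}
\newcommand{\tL}{\widetilde{\mathfrak L}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calV}{{\mathcal V}}
\newcommand{\calK}{{\mathcal K}}
\newcommand{\calQ}{{\mathcal Q}}
\newcommand{\calC}{{\mathcal C}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Exp}{Exp}

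\begin{document}
\title{Homology of quiver varieties and Kac polynomials\\
from generators and relations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
To a quiver without loops we attach a graded Lie algebra and a family of
cyclic modules, defined by explicit relations extending those of Serre. We
prove that these modules are the total homology of Nakajima quiver varieties.
This refines Hausel's formula for the Betti numbers and gives the presentation
of the cohomology ring predicted by his abelianization conjecture. We prove
that the graded root multiplicities of the Lie algebra give all coefficients of
the Kac polynomials, the case of degree zero being Kac's constant term
conjecture. A version for quivers with loops proves Hennecart's conjecture on
the valuation of Kac polynomials.
\end{abstract}

Fix a finite quiver $\Gamma$ with totally ordered vertex set $I$. It has no
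loops until the last part of \S\ref{seckac}. Write $a_{ij}$ for the number of
edges joining $i$ and $j$ in either direction, $c_{ij}=2\delta_{ij}-a_{ij}$,
and $\alpha_i$ for the standard basis of $\Z^I$. For $\vv,\w\in\N^I$ the
Nakajima quiver variety $\calM(\vv,\w)$ is either empty or smooth of dimension
$2d_{\vv,\w}$, where $d_{\vv,\w}=\sum v_iw_i-\frac12\sum c_{ij}v_iv_j$. All
(co)homology will have rational coefficients. It is concentrated in even
degrees at most $2d_{\vv,\w}$, and Hausel \cite[Theorem 1]{hausel} proved that
\begin{equation}\label{hausel}
\sum_{\vv}\sum_{r\geq0}b_{2(d_{\vv,\w}-r)}(\calM(\vv,\w))\,q^rX^\vv
=\frac{\Phi_\w}{\Phi_\0},
\end{equation}
where
\[
\Phi_\w=\sum_{\lambda}
\frac{q^{\sum_iw_i\ell(\lambda^i)-\frac12\sum_{i,j}c_{ij}\langle\lambda^i,\lambda^j\rangle}}
{\prod_{i,k}\prod_{t=1}^{m_k(\lambda^i)}(1-q^{-t})}\,X^{|\lambda|}.
\]
The sum is over $I$-tuples of partitions, $\ell$ counts the parts, $m_k$ counts
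the parts equal to $k$, and
$\langle\lambda^i,\lambda^j\rangle=\sum_{t,t'}\min(\lambda^i_t,\lambda^j_{t'})$.
By Nakajima's work \cite{nakajima}, at $q=0$ this is the character of an
integrable module of the Kac-Moody algebra $\g(\Gamma)$. Here we give
generators and relations in every degree.

Let $\fL=\fL(\Gamma)$ be the Lie algebra over $\Q$ with generators $e_{i,r}$ of
degree $(\alpha_i,r)$, for $i\in I$ and $r\geq0$, and relations
\begin{gather}
[e_{i,r},e_{i,s}]=0,\label{rel1}\\
\sum_{t+r_1+\dots+r_k=m}(-1)^t\binom{a_{ij}}{t}
[e_{i,r_1},[\dots[e_{i,r_k},e_{j,s+t}]\dots]]=0.\label{rel2}
\end{gather}
In \eqref{rel2} we take $i\neq j$, $k\geq1$ and $m,s\geq0$ with $k+m>a_{ij}$,
and sum over non-negative integers. For $m=s=0$ these are the Serre relations.
Let $\W(\w)$ be the $\fL$-module generated by a vector $\eta$ of degree zero
with relations
\begin{equation}\label{rel3}
\sum_{r_1+\dots+r_k=m}e_{i,r_1}\cdots e_{i,r_k}\eta=0
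\qquad(k\geq1,\ m\geq0,\ k+m>w_i).
\end{equation}

Let $Z$ be a set of variables, $v_i$ of which have colour $i$, and write $i(z)$
for the colour of $z$. Let $\Lambda_\vv\subset\Q[Z]$ be the ring of polynomials
symmetric in each colour. The Kirwan map
$\kappa:\Lambda_\vv\to H^*(\calM(\vv,\w))$ evaluates a polynomial on the Chern
roots of the duals of the tautological bundles. Put
\begin{equation}\label{omega}
\Omega_\w(Z)=\prod_{z\in Z}z^{-w_{i(z)}}\prod_{\{z,z'\}}(z-z')^{c_{i(z)i(z')}},
\end{equation}
each pair being written with $i(z)\leq i(z')$. Let $\Delta^2$ be the product of
the factors $(z-z')^2$ coming from pairs of equal colour. Finally let
$\calC\subset\Q[Z]$ be the ideal generated by the polynomials
\[
\prod_{z\in S}z^{w_{i(z)}}\prod_{z\in S,\ z'\notin S}(z-z')^{a_{i(z)i(z')}}
\qquad(\emptyset\neq S\subset Z).
\]

\begin{theorem}\label{main}
Let $\Gamma$ be any quiver without loops.

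{\rm(a)} There are isomorphisms
$\W(\w)_{\vv,r}\cong H_{2(d_{\vv,\w}-r)}(\calM(\vv,\w))$, characterized by
\[
\langle e_{i_1,r_1}\cdots e_{i_n,r_n}\eta,\kappa(g)\rangle=
\Res_{x_n}\cdots\Res_{x_1}x_1^{r_1}\cdots x_n^{r_n}\,g(x)\,\Omega_\w(x).
\]
Here $x_t$ has colour $i_t$, we expand in the region
$|x_1|\gg\dots\gg|x_n|$, and $\Res_x$ is the coefficient of $x^{-1}$.

{\rm(b)} The Kirwan map induces an isomorphism of rings
\[
H^*(\calM(\vv,\w))\cong\Lambda_\vv/\{g\in\Lambda_\vv:\Delta^2g\in\calC\}.
\]
\end{theorem}

For Dynkin quivers the homology was known to be a local Weyl module in the
sense of \cite{cp}, see \cite{kn}. For general quivers it was known to be
cyclic over a cohomological Hall algebra \cite{sv}; the point of (a) is the
complete list of relations. The surjectivity of $\kappa$, which our argument
recovers, is due to McGerty and Nevins \cite{mn}. Its kernel was recently
identified in \cite{hikita} with an ideal defined by the Coulomb branch. Part
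(b) is a different description. The ring $\Q[Z]/\calC$ is the cohomology of the
quotient by a maximal torus, so (b) proves for these varieties Hausel's
non-equivariant abelianization conjecture \cite[Conjecture 3.4.2]{proudfoot}.
The equivariant formula of Hausel and Proudfoot \cite{hp} uses a class of twice
the degree of $\Delta^2$.

Our second subject is the Kac polynomial $A_\Gamma(\alpha,q)$, which counts the
absolutely indecomposable representations of $\Gamma$ of dimension
$\alpha\neq\0$ over ${\mathbb F}_q$ up to isomorphism.

\begin{theorem}\label{kacall}
For every quiver without loops and every $\alpha\neq\0$,
\[
\sum_{r\geq0}\dim\fL_{\alpha,r}\;q^r=\frac{A_\Gamma(\alpha,q)}{1-q}.
\]
\end{theorem}

Setting $q=0$ gives Kac's constant term conjecture \cite{kac2}, proved in
\cite{cbvdb} for indivisible $\alpha$ and in \cite{hausel} in general. The
proof of Theorem~\ref{kacall} needs only Hua's formula \cite{hua} and algebra.
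It also yields the positivity theorem of \cite{hlrv}. In \S\ref{seckac} we
deduce a formula for the linear coefficient, extend the theorem to quivers with
loops, and find the lowest term of every Kac polynomial.

Other Lie algebras whose characters are given by Kac polynomials come from
geometry. The BPS Lie algebra is a generalized Kac-Moody algebra \cite{dhs},
but its generators are intersection cohomology groups. Jindal and Negu\c t
\cite{jn} describe it as a space of polynomials. The nilpotent cohomological
Hall algebra is a quotient of an explicit Yangian, and is identified with it in
affine type \cite{dpssv}. We do not compare $\fL$ with these algebras. To our
knowledge Theorem~\ref{kacall} is the first presentation, read off from the
graph alone, that accounts for all coefficients for an arbitrary quiver. When
all $a_{ij}\leq1$ our relations are the usual current algebra relations, as in
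\cite{mry,svv}. For multiple edges the relations with $1<k\leq a_{ij}$ are
added to these.

The method is to induce $\W(\w)$ to a Lie algebra with modes $r\in\Z$ and to
show that the induced module has character $\Phi_\w$. The count follows the
functional model of Feigin and Stoyanovsky \cite{fs} and Georgiev's use of
tensor products of level one modules \cite{georgiev}. The same filtration, in
deformed form, is used in \cite{jn}, and the shuffle algebras of \cite{jn,mw}
have Hilbert series given by Hua's formula. Extracting a Lie algebra from such
a count is an idea of \cite{dm,dfr}, where it is applied to Donaldson-Thomas
invariants of symmetric quivers. What we add is that
\eqref{rel1}--\eqref{rel3} are exactly the relations which make the count work,
and the comparison with homology.

\section{Currents and rational functions}\label{secalg}

The character of a graded space is $\ch V=\sum\dim V_{\vv,r}\,q^rX^\vv$. Put
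$E_i(x)=\sum_{r\geq0}e_{i,r}x^{-r-1}$, and for a polynomial $f(x,y)$ put
\[
R^k_{ij}(f)=\Res_x\Res_y\,f(x,y)\,(\ad E_i(x))^kE_j(y).
\]
The left side of \eqref{rel2} is
$R^k_{ij}(x^{k+m-a_{ij}-1}y^s(x-y)^{a_{ij}})$. So \eqref{rel2} says that
$R^k_{ij}(f)=0$ whenever $(x-y)^{a_{ij}}$ divides $f$. Likewise \eqref{rel3}
says that $x^{w_i}E_i(x)^k\eta$ has no negative powers of $x$.

\paragraph{Shifting the modes.}
Consider the derivations $T:e_{i,r}\mapsto re_{i,r-1}$ and
$D_m:e_{i,r}\mapsto e_{i,r+m}$ for $m\geq1$, and the endomorphism
$\sigma:e_{i,r}\mapsto e_{i,r+1}$, of the free Lie algebra.

\begin{lemma}\label{shift}
The maps $T$, $D_m$ and $\sigma$ descend to $\fL$. Let $n=\sum_i\alpha(i)$ be
the height of $\alpha\neq\0$, and let $u=D_1/n$. Then $\fL_\alpha$ is a free
$\Q[u]$-module of finite rank, on which $\sigma-u^n$ is nilpotent.
\end{lemma}

\begin{proof}
The derivations preserve \eqref{rel1}, so we may work modulo that relation. We
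have $TE_i=-E_i'$ and $D_mE_i=x^mE_i-\sum_{r<m}e_{i,r}x^{m-1-r}$. Therefore
\begin{align*}
TR^k_{ij}(f)&=R^k_{ij}(\partial_xf+\partial_yf),\\
D_mR^k_{ij}(f)&=R^k_{ij}((kx^m+y^m)f)-k\sum_{r<m}[e_{i,r},R^{k-1}_{ij}(x^{m-1-r}f)],
\end{align*}
where $R^0_{ij}=0$. So $T$ and $D_m$ preserve the ideal of relations.

For each word $i_1\dots i_n$ of degree $\alpha$ define a linear map $B$ on
$\Q[z_1,\dots,z_n]$ by
$B(z_1^{r_1}\cdots z_n^{r_n})=[e_{i_1,r_1},[\dots,e_{i_n,r_n}]\dots]$. The
images span the part of degree $\alpha$. The map $B$ turns multiplication by
$\sum z_t^m$ into $D_m$, and multiplication by $z_1\cdots z_n$ into $\sigma$.
Thus in degree $\alpha$ the map $\sigma$ is a polynomial in the $D_m$, and it
descends to $\fL$. Moreover $\fL_\alpha$ is a finitely generated module over
the symmetric polynomials in $z_1,\dots,z_n$.

We claim that $B$, with values in $\fL$, kills an ideal whose zero set lies in
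the line $z_1=\dots=z_n$. By induction it kills an ideal whose zero set lies in
$z_2=\dots=z_n$. By the Leibniz rule, \eqref{rel1} and the case $k=1$ of
\eqref{rel2}, it also kills all multiples of $\prod_{t>1}(z_1-z_t)^a$, where
$a=\max a_{ij}$. This proves the claim.

By the Nullstellensatz every symmetric polynomial vanishing on the line acts
nilpotently on $\fL_\alpha$. This applies to $\sigma-u^n$ and to the
polynomials $\sum_t(z_t-u)^m$, which together with $u$ generate the symmetric
polynomials. Hence $\fL_\alpha$ is finitely generated over $\Q[u]$. Finally $T$
is locally nilpotent and $[T,u]=1$, so $\fL_\alpha=\Q[u]\otimes\ker T$.
\end{proof}

Let $N_\alpha(q)\in\N[q]$ be the Hilbert polynomial of
$\fL_\alpha/u\fL_\alpha$. Let $\tL$ be the direct limit of
$\fL\xrightarrow{\sigma}\fL\xrightarrow{\sigma}\cdots$. It is a graded Lie
algebra with generators $e_{i,r}$, $r\in\Z$, and its defining relations are the
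translates of \eqref{rel1} and \eqref{rel2} by the powers $\sigma^{-N}$. By
Lemma~\ref{shift} we have
$\fL_\alpha\subset\tL_\alpha=\fL_\alpha[u^{-1}]$, and so
\begin{equation}\label{twochar}
\ch\fL=\sum_\alpha\frac{N_\alpha(q)}{1-q}X^\alpha,\qquad
\ch(\tL/\fL)=\sum_\alpha\frac{N_\alpha(q)}{q-1}X^\alpha,
\end{equation}
the first series being expanded in $q$ and the second in $q^{-1}$.

\paragraph{Locality.}
Put $e_i(x)=\sum_{r\in\Z}e_{i,r}x^{-r-1}$. A vector in an $\tL$-module is
{\em smooth} if for each $i$ it is killed by $e_{i,r}$ for all large $r$. A
module is smooth if all its vectors are. By \eqref{rel1} the powers $e_i(x)^k$
are defined on smooth modules.

\begin{lemma}\label{local}
A module generated by a smooth vector is smooth. On a smooth module we have,
for $i\neq j$ and $k,l\geq1$,
\[
(x-y)^{a_{ij}\min(k,l)}\,[e_i(x)^k,e_j(y)^l]=0.
\]
\end{lemma}

\begin{proof}
Write $a=a_{ij}$. The relations with $k=1$ say that
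$r\mapsto[e_{i,r},e_{j,p-r}]$ is a polynomial function of degree less than $a$.
Let $\xi$ be smooth and $p$ large. This commutator kills $\xi$ for $a$ values
of $r$ near $p/2$, hence for all $r$. So $e_{j,s}\xi$ is smooth, and the first
claim follows.

For the second, truncate: put $E=\sum_{r\geq-N}e_{i,r}x^{-r-1}$, which equals
$x^N\sigma^{-N}E_i(x)$, and $Y=\sum_{r\geq-N}e_{j,r}y^{-r-1}$. Applying
$\sigma^{-N}$ to \eqref{rel2} shows that for $t\geq1$ the series
$(x-y)^a(\ad E)^tY$ contains no monomial $x^py^s$ with $p<N$ and $s<N$. Now
\begin{equation}\label{binom}
[E^k,Y]=\sum_{t=1}^k\binom kt\bigl((\ad E)^tY\bigr)E^{k-t}.
\end{equation}
For a vector $\xi$, the exponents of $x$ in $E^{k-t}\xi$ are bounded below
independently of $N$. So any given coefficient of $(x-y)^a[E^k,Y]\xi$ vanishes
for large $N$. For large $N$ it also equals the corresponding coefficient of
$(x-y)^a[e_i(x)^k,e_j(y)]\xi$. This settles the case $l=1$.

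It follows that $\prod_t(x-y_t)^a$ kills
$[e_i(x)^k,e_j(y_1)\cdots e_j(y_l)]$. After applying this to a vector, each
coefficient in $x$ has its exponents in the $y_t$ bounded below, so we may put
all $y_t=y$. Thus $(x-y)^{al}$ kills $[e_i(x)^k,e_j(y)^l]$. Exchanging $i$ and
$j$ shows that $(x-y)^{ak}$ does too.
\end{proof}

\paragraph{Modules defined by residues.}
Let $\calF_\w=\bigoplus_\vv\Lambda_\vv^\vee$, where ${}^\vee$ denotes the graded
dual, and let $1\in\Lambda_\0^\vee$ be the obvious element. For
$\xi\in\Lambda_\vv^\vee$ and $g\in\Lambda_{\vv+\alpha_i}$ put
\begin{equation}\label{fock}
\langle e_i(x)\xi,g\rangle=
\left\langle\xi,\ g(Z,x)\,\frac{\Omega_\w(Z,x)}{\Omega_\w(Z)}\right\rangle,
\end{equation}
where $x$ has colour $i$ and the fraction is expanded in
$\Lambda_\vv((x^{-1}))$. These are the vertex operators of Frenkel and Kac
\cite{fk} in functional form. Give the dual of the degree $m$ part of
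$\Lambda_\vv$ the degree $(\vv,d_{\vv,\w}-m)$. Then $e_{i,r}$ has degree
$(\alpha_i,r)$, and it kills any given vector for large $r$. Iterating
\eqref{fock} gives
\begin{equation}\label{iter}
\langle e_{i_1}(x_1)\cdots e_{i_n}(x_n)\xi,g\rangle=G(x)\,\Omega_\0(x),
\end{equation}
expanded in $|x_1|\gg\dots\gg|x_n|$. Here $G$ is a Laurent polynomial which is
unchanged when the operators are reordered along with their variables. For
$\xi=1$ the right side is $g(x)\Omega_\w(x)$.

For a polynomial $f(x,y)$ let
$f^{[k]}=\Res_xf(x,y)/\prod_{t=1}^k(x-z_t)$, expanded for large $x$. This is a
polynomial in $z_1,\dots,z_k,y$. Write $\Delta(Z')$ for the Vandermonde product
of a set $Z'$ of variables.

\begin{lemma}\label{divdiff}
Divide $z_1,\dots,z_k$ into $b$ non-empty blocks $Z_s$, and suppose that
$(x-y)^{ab}$ divides $f$. Then $f^{[k]}\prod_s\Delta(Z_s)$ lies in the ideal
generated by the $(z_t-y)^a$.
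\end{lemma}

\begin{proof}
By partial fractions, $\Delta(Z_s)/\prod_{z\in Z_s}(x-z)$ is a combination of
the $1/(x-z)$ with polynomial coefficients. Modulo $(z-y)^a$, the series
$(x-y)^a/(x-z)$ is a polynomial in $x$. So modulo the ideal we are taking the
residue of a polynomial.
\end{proof}

\begin{lemma}\label{module}
Formula \eqref{fock} makes $\calF_\w$ a smooth $\tL$-module, in which $1$
satisfies the relations \eqref{rel3}.
\end{lemma}

\begin{proof}
Relation \eqref{rel1} follows from \eqref{iter}, since $(x_1-x_2)^2$ is a
polynomial. Let $a=a_{ij}$, and let $\delta(z,y)$ be the difference of the
expansions of $(z-y)^{-a}$ for large $z$ and for large $y$. It is killed by
$(z-y)^a$. By \eqref{iter}, every matrix coefficient of the commutator
$[e_i(z_1),[\dots[e_i(z_k),e_j(y)]\dots]]$ has the form
\begin{equation}\label{nested}
G(z,y)\,\Delta(z_1,\dots,z_k)^2\prod_t\delta(z_t,y)
\end{equation}
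with $G$ a Laurent polynomial. To obtain $\sigma^{-N}R^k_{ij}(f)$ one
multiplies this commutator by $(z_1\cdots z_ky)^{-N}f^{[k]}$ and takes the
residue in all variables. If $(x-y)^a$ divides $f$, then $f^{[k]}$ kills
\eqref{nested}, by Lemma~\ref{divdiff} with $b=1$.

Similarly, for $f\in x^{w_i}\Q[x]$, the number
$\langle\Res_xfE_i(x)^k1,g\rangle$ is the residue in all variables of
$f^{[k]}g\,\Delta^2\prod z_t^{-w_i}$. It vanishes by Lemma~\ref{divdiff} with
$y=0$ and $a=w_i$.
\end{proof}

\paragraph{The induced module.}
Let $P(\w)=U(\tL)\otimes_{U(\fL)}\W(\w)$. By the Poincar\'e-Birkhoff-Witt
theorem it contains $\W(\w)$, and as graded vector spaces
\begin{equation}\label{pbw}
P(\w)\cong{\rm Sym}(\tL/\fL)\otimes\W(\w).
\end{equation}
Our main algebraic result is the following.

\begin{proposition}\label{count}
We have $\ch P(\w)=\Phi_\w$, expanded in $q^{-1}$. The map $\W(\w)\to\calF_\w$
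sending $\eta$ to $1$ is injective.
\end{proposition}

\begin{proof}
{\em Step 1: poles.} The module $P=P(\w)$ is smooth by Lemma~\ref{local}. The
series $e_i(x)-E_i(x)$ has no negative powers of $x$ and commutes with
$E_i(x)$. So by \eqref{rel3} the series $x^{w_i}e_i(x)^k\eta$ has no negative
powers of $x$.

Fix $\vv$ and a linear form $\xi$ on $P_{\vv,r}$, extended by zero. Consider
\begin{equation}\label{coeff}
\langle\xi,\ e_{i_1}(y_1)^{k_1}\cdots e_{i_m}(y_m)^{k_m}\eta\rangle,
\qquad\textstyle\sum_t k_t\alpha_{i_t}=\vv,
\end{equation}
and multiply it by
\begin{equation}\label{denom}
\prod_ty_t^{w_{i_t}}\prod_{i_t<i_{t'}}(y_t-y_{t'})^{a_{i_ti_{t'}}\min(k_t,k_{t'})}.
\end{equation}
By Lemma~\ref{local} the product does not depend on the order of the operators.
Moving any one of them next to $\eta$ shows that no negative powers occur.
Being homogeneous, the product is a polynomial. By smoothness \eqref{coeff}
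lies in the field $\Q((y_1))\cdots((y_m))$, so it is the expansion of this
polynomial divided by \eqref{denom}.

When all $k_t=1$ we obtain a rational function $\phi_\xi(Z)$. It is symmetric
in each colour, homogeneous of degree $-r-\sum v_i$, and it determines $\xi$.
In particular $P_{\vv,r}$ is finite dimensional.

Let $\lambda$ be a tuple of partitions with $|\lambda|=\vv$. Group the
variables of colour $i$ into {\em clusters} of sizes $\lambda^i_1,\lambda^i_2,
\dots$, and set the variables of each cluster equal to one new variable. Call
the resulting function $\phi_\xi|_\lambda$. Its expansion is the corresponding
series \eqref{coeff}, so its denominator divides \eqref{denom}.

{\em Step 2: zeros.} Order the tuples $\lambda$ totally, by comparing
lexicographically the first components in which they differ. Let $F_\lambda$ be
the space of $\xi\in P_\vv^\vee$ with $\phi_\xi|_\mu=0$ for all $\mu>\lambda$.
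Let $\xi\in F_\lambda$, and take two clusters of the same colour, of sizes
$k\geq l$ and with variables $y,y'$. We claim that $(y-y')^{2l}$ divides the
numerator of $\phi_\xi|_\lambda$.

In the numerator of $\phi_\xi$ specialize all clusters except the second. This
gives a polynomial $f(y,x_1,\dots,x_l)$, which also depends on the variables of
the other clusters. Replacing the parts $k,l$ of $\lambda$ by $k+1,1^{l-1}$
gives a larger tuple. Hence $f(y,y,x_2,\dots,x_l)=0$. By symmetry, the
derivative of this expression in $y$ is $(k+1)\,\partial_{x_1}f|_{x_1=y}$. So
$(x_1-y)^2$ divides $f$. Therefore $\prod_t(x_t-y)^2$ divides $f$, which proves
the claim.

Define $\Omega_\lambda$ by formula \eqref{omega} in the cluster variables,
except that a pair of clusters of colours $i,j$ and sizes $k,l$ has exponent
$c_{ij}\min(k,l)$. Let $\Lambda_\lambda$ be the ring of polynomials in the
cluster variables that are invariant under permutations of clusters of equal
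colour and size. We have constructed a map
\[
\theta_\lambda:F_\lambda\to\Lambda_\lambda,\qquad
\xi\mapsto\phi_\xi|_\lambda/\Omega_\lambda.
\]
Its kernel is $F_{\lambda'}$ for the predecessor $\lambda'$ of $\lambda$. For
the smallest $\lambda$, all of whose parts are $1$, the kernel is zero. For the
largest, $F_\lambda=P_\vv^\vee$.

{\em Step 3: each $\theta_\lambda$ is onto.} Let $N\geq1$ bound the parts of
$\lambda$. Let $v^s_i$ be the number of parts of $\lambda^i$ that are at least
$s$. By Lemma~\ref{module}, $\fL$ kills $1\in\calF_\0$, and there is a map of
$\tL$-modules
\begin{equation}\label{layers}
P\to\calF_\w\otimes\calF_\0^{\otimes(N-1)},\qquad\eta\mapsto1^{\otimes N}.
\end{equation}
Choose homogeneous $g_s\in\Lambda_{\vv^s}$ and let $\xi$ be the pull-back of
$g_1\otimes\dots\otimes g_N$. By \eqref{iter},
\[
\phi_\xi=\sum g_1(Z_1)\Omega_\w(Z_1)\prod_{s\geq2}g_s(Z_s)\Omega_\0(Z_s),
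\]
summed over all decompositions $Z=Z_1\sqcup\dots\sqcup Z_N$ in which $Z_s$ has
$v^s_i$ variables of colour $i$.

A term survives in $\phi_\xi|_\mu$ only if every $Z_s$ meets every cluster at
most once. In that case
\[
\mu^i_1+\dots+\mu^i_t\leq\sum_s\min(t,v^s_i)=\lambda^i_1+\dots+\lambda^i_t
\qquad\text{for all }i,t.
\]
This implies $\mu\leq\lambda$, so $\xi\in F_\lambda$. For $\mu=\lambda$,
equality for all $t$ forces $Z_s$ to meet exactly the clusters of size at least
$s$. Write $Y_{\geq s}$ for the set of their variables. Two clusters of sizes
$k,l$ then both meet exactly $\min(k,l)$ of the sets $Z_s$, and every cluster
meets $Z_1$. Hence
\[
\theta_\lambda(\xi)=\prod_{i,t}\lambda^i_t!\ \prod_sg_s(Y_{\geq s}).
\]
These products span a subalgebra of $\Lambda_\lambda$. It contains the power
sums in the clusters of colour $i$ and size at least $s$, and hence, by
subtraction, those in the clusters of colour $i$ and size exactly $s$. So it is
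all of $\Lambda_\lambda$.

{\em Step 4: conclusion.} We have
\[
\deg\Omega_\lambda=\tfrac12\sum_{i,j}c_{ij}\langle\lambda^i,\lambda^j\rangle
-\tfrac12\sum_ic_{ii}v_i-\sum_iw_i\ell(\lambda^i),
\]
while $\deg\phi_\xi=-r-\frac12\sum c_{ii}v_i$. So the part of $\Lambda_\lambda$
of degree $m$ contributes to $P_{\vv,r}$ for
\[
r=\sum_iw_i\ell(\lambda^i)-\tfrac12\sum_{i,j}c_{ij}\langle\lambda^i,\lambda^j\rangle-m.
\]
Summing over $m$ gives the term of $\Phi_\w$ indexed by $\lambda$. This proves
the first statement.

By induction on $\lambda$, the forms constructed in Step 3 span $P_\vv^\vee$.
An element of $\W(\w)$ with image $\zeta$ in $\calF_\w$ is sent by
\eqref{layers} to $\zeta\otimes1\otimes\dots\otimes1$. If $\zeta=0$, the
element is killed by all these forms, and so it is zero.
\end{proof}

\section{Homology of Nakajima quiver varieties}

We use the following model \cite{nakajima}. Let $h$ run over the arrows of the
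doubled quiver, with source $s(h)$, target $t(h)$, opposite arrow $\bar h$ and
signs $\epsilon(h)=-\epsilon(\bar h)$. Let $\dim V_i=v_i$. Consider linear maps
$B_h:V_{s(h)}\to V_{t(h)}$, $I_i:\C^{w_i}\to V_i$ and $J_i:V_i\to\C^{w_i}$ with
\[
\sum_{t(h)=i}\epsilon(h)B_hB_{\bar h}+I_iJ_i=0\qquad(i\in I).
\]
Such data are {\em stable} if $\ker J$ contains no non-zero $B$-invariant
graded subspace. The stable data form a principal
$\prod{\rm GL}(V_i)$-bundle over $\calM(\vv,\w)$.

By a {\em family} we mean a projective scheme $Y$ with vector bundles $\calV_i$
and bundle maps $B_h,J_i$ which, together with $I_i=0$, satisfy these equations
and are stable in each fibre. A family defines a morphism $Y\to\calM(\vv,\w)$
under which the tautological bundles pull back to the $\calV_i$. A class
$\zeta$ in the rational Chow group of $Y$ gives a form
$\xi_\zeta\in\Lambda_\vv^\vee$, by integrating $\kappa(g)$ over $\zeta$. This
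form lies in the image of the transpose
$\kappa^\vee:H_*(\calM(\vv,\w))\to\Lambda_\vv^\vee$. The next lemma is a
version of Nakajima's Hecke correspondence.

\begin{lemma}\label{hecke}
Given a family $Y$ of dimension vector $\vv$, a class $\zeta$, and $r\geq0$,
there are a family $Y'$ of dimension vector $\vv+\alpha_i$ and a class $\zeta'$
with $e_{i,r}\xi_\zeta=\xi_{\zeta'}$ in $\calF_\w$.
\end{lemma}

\begin{proof}
On $Y$ we have the complex
\[
\calV_i\xrightarrow{\ (B_h,J_i)\ }
\calK=\bigoplus_{s(h)=i}\calV_{t(h)}\oplus{\mathcal O}^{w_i}
\xrightarrow{\ \tau\ }\calV_i,
\]
where $\tau=\sum\epsilon(\bar h)B_{\bar h}$, extended by zero on
${\mathcal O}^{w_i}$. By stability the first map is injective in each fibre, so
$\calQ=\calK/\calV_i$ is a vector bundle. Let $\pi:{\mathbb P}(\calQ)\to Y$ be
its bundle of lines, and put $x=c_1({\mathcal O}(1))$. The map $\tau$ gives a
section of $\calV_i\otimes{\mathcal O}(1)$. Let $Y'$ be its zero scheme.

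On $Y'$ let $\calV'_i\subset\calK$ be the preimage of
${\mathcal O}(-1)\subset\calQ$, and put $\calV'_j=\calV_j$ for $j\neq i$. As
maps out of $\calV'_i$ take the components of its inclusion in $\calK$. As maps
into $\calV'_i$ take the old maps into $\calV_i\subset\calV_i'$. The equation
at $i$ holds because $\tau$ vanishes on $\calV'_i$, and the other equations are
unchanged. In any fibre, an invariant graded subspace of $\ker J$ meets the old
spaces in zero, by their stability. It is therefore concentrated at $i$. As
there are no loops it maps to zero in $\calK$, so it is zero. Thus $Y'$ is a
family.

Let $\zeta'$ be $x^r$ times the class obtained by capping $\pi^*\zeta$ with the
localized top Chern class of the section \cite[\S14.1]{fulton}. Let $Z$ stand
for the Chern roots of the duals of the $\calV_j$. The image of $\zeta'$ in
${\mathbb P}(\calQ)$ is $x^r\prod_{i(z)=i}(x-z)\cap\pi^*\zeta$, and the
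additional Chern root of the dual of $\calV_i'$ is $x$. The projective bundle
formula reads
$\pi_*(f(x)\cap\pi^*\zeta)=\Res_x(f(x)/c_\calQ(x))\cap\zeta$, where
\[
c_\calQ(x)=\sum_tc_t(\calQ)\,x^{{\rm rk}\calQ-t}
=x^{w_i}\prod_{z\in Z}(x-z)^{a_{i\,i(z)}}\Big/\prod_{i(z)=i}(x-z).
\]
It is also valid for $\calQ=0$, when both sides vanish. Therefore
\[
\xi_{\zeta'}(g)=\Bigl\langle\xi_\zeta,\
\Res_x\,x^{r-w_i}g(Z,x)\prod_{z\in Z}(x-z)^{c_{i\,i(z)}}\Bigr\rangle.
\]
Up to a sign, which we absorb in $\zeta'$, this is \eqref{fock}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Since $\W(\0)=\Q$, Proposition~\ref{count} and \eqref{pbw} give
$\ch\W(\w)=\Phi_\w/\Phi_\0$. By \eqref{hausel}, the spaces $\W(\w)_{\vv,r}$ and
$H_{2(d_{\vv,\w}-r)}(\calM(\vv,\w))$ have the same dimension. By
Proposition~\ref{count} we may regard $\W(\w)$ as the subspace $U(\fL)1$ of
$\calF_\w$. Starting from the point $\calM(\0,\w)$ and applying
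Lemma~\ref{hecke} repeatedly, we see that this subspace lies in the image of
$\kappa^\vee$. By the equality of dimensions, $\kappa^\vee$ is injective with
image $\W(\w)$. Together with \eqref{iter} this proves (a).

It follows that $\kappa$ is surjective. Its kernel consists of those $g$ for
which the iterated residue of $p\,g\,\Omega_\w$ vanishes for every $p\in\Q[Z]$
and every ordering of $Z$. Apply this also to the quiver $\Gamma^{\rm ab}$ with
vertex set $Z$ and with $a_{i(z)i(z')}$ edges between $z$ and $z'$, taking
dimension $1$ and framing $w_{i(z)}$ at the vertex $z$. Its function
\eqref{omega} is $\pm\Omega_\w/\Delta^2$. Hence $g\in\ker\kappa$ if and only if
$\Delta^2g$ lies in the kernel of the Kirwan map for $\Gamma^{\rm ab}$.

The quiver variety of $\Gamma^{\rm ab}$ is toric hyperk\"ahler. By
\cite{konno}, \cite[Theorem 1.1 and \S8]{hs}, the kernel of its Kirwan map is
generated by the products of the weights of the edges in a cut of the framed
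graph. This graph has one further vertex, joined to each $z$ by $w_{i(z)}$
edges of weight $z$, and an edge between $z$ and $z'$ has weight $\pm(z-z')$.
So the kernel is $\calC$. (If the framed graph is disconnected, the variety is
empty and $1\in\calC$.) This proves (b).
\end{proof}

Loops cannot be allowed in (b). For the Jordan quiver with $\vv=2$ and $\w=1$,
the cuts give $z_1z_2$, $z_1\Delta^2$ and $z_2\Delta^2$. The right side of (b)
is then $\Q$, whereas the Hilbert scheme of two points in the plane has
$b_2=1$.

\section{Kac's conjecture in all degrees}\label{seckac}

For a series $f(q,X)$ without constant term in $X$, put
$\Exp f=\exp\sum_{m\geq1}f(q^m,X^m)/m$. We use the following identity
\cite[Theorems 4.6 and 4.9]{hua}. It holds also when $\Gamma$ has $g_i$ loops
at $i$, provided that we put $c_{ii}=2-2g_i$.

\begin{theorem}[Hua]\label{hua}
In $\Q(q)[[X]]$ we have
$\displaystyle\Phi_\0=\Exp\sum_{\alpha\neq\0}\frac{A_\Gamma(\alpha,q)}{q-1}X^\alpha$.
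\end{theorem}

\begin{proof}[Proof of Theorem~\ref{kacall}]
By Proposition~\ref{count}, \eqref{pbw} and \eqref{twochar},
\[
\Phi_\0=\ch{\rm Sym}(\tL/\fL)=\Exp\sum_\alpha\frac{N_\alpha(q)}{q-1}X^\alpha
\]
in $\Q((q^{-1}))[[X]]$. As $\Exp$ is injective, Theorem~\ref{hua} gives
\begin{equation}\label{NA}
A_\Gamma(\alpha,q)=N_\alpha(q).
\end{equation}
Now use the first formula of \eqref{twochar}.
\end{proof}

\paragraph{Consequences for the coefficients.}
The part $\n$ of $\fL$ with $r=0$ is generated by the elements $e_i=e_{i,0}$,
subject to the Serre relations. It is thus the positive part of $\g(\Gamma)$
\cite[Theorem 9.11]{kac0}, and we recover
$A_\Gamma(\alpha,0)=\dim\n_\alpha$. The next coefficient can also be expressed
in terms of $\g(\Gamma)$.

\begin{corollary}
Let ${\mathcal I}$ be the left ideal of $U=U(\n)$ generated by the $e_i^2$, the
$e_ie_j$ with $i\neq j$ and $a_{ij}=0$, and the
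$e_i^{a_{ij}-1}(e_ie_j+e_je_i)$ with $a_{ij}>0$. The coefficient of $q$ in
$A_\Gamma(\alpha,q)$ is $\dim(U/{\mathcal I})_\alpha-\dim\n_\alpha$.
\end{corollary}

\begin{proof}
Write $a=a_{ij}$. The part of $\fL$ with $r=1$ is the $U$-module generated by
the $u_i=e_{i,1}$, subject to the relations of degree one. These are
\[
e_iu_i=0,\qquad e_i^ku_j=0\ \ (k>a),\qquad
ke_i^{k-1}e_ju_i+ae_i^ku_j=0\ \ (k\geq\max(a,1)).
\]
Apart from $e_iu_i=0$, they amount to $e_iu_j=0$ if $a=0$, and to
\[
e_i^{a-1}(e_iu_j+e_ju_i)=0,\qquad e_i^{a+1}u_j=0\qquad\text{if }a>0.
\]
The augmentation ideal $U_+$ is the $U$-module generated by the $u_i=e_i$,
subject to the Serre relations with the last letter of each word read as a
generator. Modulo the $e_iu_i$ these become $e_i^{a+1}u_j=(a+1)e_i^ae_ju_i$.
For $a=0$ this follows from the relations above. For $a>0$, given
$e_i^{a-1}(e_iu_j+e_ju_i)=0$, it is equivalent to $e_i^{a+1}u_j=0$. So the part
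of $\fL$ with $r=1$ is $U_+/{\mathcal I}$, and Theorem~\ref{kacall} applies.
\end{proof}

For example, take two vertices joined by three edges and $\alpha=(2,3)$. Then
$\dim U_\alpha=10$, $\dim{\mathcal I}_\alpha=5$ and $\dim\n_\alpha=2$, so
$A_\Gamma(\alpha,q)=2+3q+\cdots$.

\begin{corollary}
Let $\Gamma'$ be obtained from $\Gamma$ by adding edges between distinct
vertices, and let $\w'\geq\w$. Then
$A_{\Gamma'}(\alpha,q)-A_\Gamma(\alpha,q)\in\N[q]$. For every $r$, the Betti
number of $\calM_{\Gamma'}(\vv,\w')$ in degree $2r$ below the middle is at
least that of $\calM_\Gamma(\vv,\w)$ in degree $2r$ below the middle.
\end{corollary}

\begin{proof}
By the reformulation at the start of \S\ref{secalg}, the relations for
$(\Gamma',\w')$ follow from those for $(\Gamma,\w)$. We get graded surjections
$\fL(\Gamma')\to\fL(\Gamma)$ and $\W_{\Gamma'}(\w')\to\W_\Gamma(\w)$, the first
commuting with $D_1$. Apply \eqref{NA} and Theorem~\ref{main}(a).
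\end{proof}

\paragraph{Quivers with loops.}
Now let $\Gamma$ have $g_j$ loops at the vertex $j$. Call $j$ {\em real} if
$g_j=0$ and {\em imaginary} otherwise. Put $c_{jj}=2-2g_j$, and for imaginary
$j$ put $a_{jj}=2g_j-2$. Following Bozec \cite{bozec}, we take as {\em letters}
the pairs $(j,l)$, where $l=1$ for real $j$ and $l\geq1$ is arbitrary for
imaginary $j$. For a real vertex we abbreviate $(i,1)$ to $i$.

Let $\fL$ have generators $e_{(j,l),r}$, $r\geq0$, of degree
\[
\bigl(l\alpha_j,\ r+1+(g_j-1)l\bigr).
\]
Impose \eqref{rel1} for real $i$. For all $f$ divisible by
$(x-y)^{a_{ij}\min(k,l)}$, impose also
\begin{align}
\Res_x\Res_yf\,(\ad E_i(x))^kE_{(j,l)}(y)&=0&&(i\text{ real},\ j\neq i,\ k\geq1),\label{loop1}\\
\Res_x\Res_yf\,[E_{(i,k)}(x),E_{(j,l)}(y)]&=0&&(i,j\text{ imaginary}).\label{loop2}
\end{align}
Without loops this is the earlier definition. When all vertices are imaginary,
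the next theorem is essentially contained in \cite{mozgovoy} combined with
\cite{dm,dfr}.

\begin{theorem}\label{loops}
With this definition of $\fL$, Theorem~\ref{kacall} holds for every quiver.
\end{theorem}

\begin{proof}
We go through \S\ref{secalg} with $\w=\0$. We refine the grading by recording
the multiset of letters. There are finitely many such multisets in each degree
$\alpha$.

The proof of Lemma~\ref{shift} applies to each multiset, with $n$ its number of
elements. The formula for $D_mR^k$ still preserves the ideal, because
$a_{ij}\min(k,l)$ does not decrease with $k$. For \eqref{loop2} we use that
formula with $k=1$, where \eqref{rel1} is not needed. Hence \eqref{twochar}
holds.

For real $i$ write $e_{(i,k)}(x)=e_i(x)^k$. The first part of Lemma~\ref{local}
is unchanged. The second becomes
\[
(x-y)^{a_{ij}\min(k,l)}[e_{(i,k)}(x),e_{(j,l)}(y)]=0,
\]
unless $i=j$ is real. For two real vertices this was proved above. For two
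imaginary vertices it is \eqref{loop2}. For $i$ real and $j$ imaginary it
follows from \eqref{binom} as before, since
$\min(t,l)\leq\min(k,l)$ for $t\leq k$.

Let $P$ be induced from the trivial $\fL$-module. Fix the multiset of imaginary
letters, that is, the partitions $\lambda^j$ at the imaginary vertices. The
function $\phi_\xi$ has one variable for each letter. We treat the variable of
an imaginary letter $(j,l)$ as a cluster of size $l$, and specialize only
variables of real colour. Include in \eqref{denom} the pairs of clusters of the
same imaginary colour; their exponents are even. Steps 1 and 2 of
Proposition~\ref{count} then apply and give the maps $\theta_\lambda$.

For Step 3, define series $e_j(x)$ on $\calF_\0$ for all $j\in I$ by
\eqref{omega} and \eqref{fock}. Formula \eqref{iter} remains valid. Let
$e_j^{(s)}(x)$ be this series acting on the $s$-th factor of
$\calF_\0^{\otimes N}$. Let a real letter $i$ act by $\sum_se_i^{(s)}(x)$. Let
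an imaginary letter $(j,l)$ act by $e_j^{(1)}(x)\cdots e_j^{(l)}(x)$ if
$l\leq N$, and by zero otherwise.

We check the relations and their translates. Those among real letters follow
from the proof of Lemma~\ref{module}, and \eqref{loop2} follows from
\eqref{iter}. Consider \eqref{loop1} with $j$ imaginary. The $k$-fold
commutator is a sum over the ways to distribute $z_1,\dots,z_k$ among the first
$l$ factors. By \eqref{nested}, a matrix coefficient of one summand has the
form $G\prod_s\Delta(Z_s)^2\prod_t\delta(z_t,y)$, with at most $\min(k,l)$
non-empty blocks $Z_s$. By Lemma~\ref{divdiff} it is killed by $f^{[k]}$. So
$\calF_\0^{\otimes N}$ is an $\tL$-module. The vector $1^{\otimes N}$ is killed
by $\fL$, because $e_j(x)1$ has no negative powers of $x$.

In the formula for $\phi_\xi$ in Step 3, only the real variables are now
distributed. The variable of an imaginary letter $(j,l)$ belongs to each of
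$Z_1,\dots,Z_l$. These are exactly the sets met by a real cluster of size $l$
in a surviving term. So the formula for $\theta_\lambda(\xi)$ is the same up to
a positive constant, and $\theta_\lambda$ is onto.

Finally, our grading is chosen so that
$\deg\phi_\xi=-r-\frac12\sum c_{ii}v_i$ still holds. Step 4 gives
$\ch P=\Phi_\0$, and we conclude by Theorem~\ref{hua} as before.
\end{proof}

If the support of $\alpha$ contains a loop, the constant term of
$A_\Gamma(\alpha,q)$ vanishes. The analogue of Kac's conjecture proved in
\cite{bsv} concerns nilpotent representations instead. We can now give an
analogue for the Kac polynomial itself.

Let $S$ be the set of imaginary vertices in the support of $\alpha$, and write
$n_j$ for the coordinates of $\alpha$. Define a loop-free quiver
$\Gamma^\alpha$ as follows: keep the real vertices and those of $S$, delete the
loops, and replace each edge between a real vertex and $j\in S$ by $n_j$ edges.
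Let $\bar\alpha$ agree with $\alpha$ at the real vertices and equal $1$ on $S$.

\begin{corollary}
Suppose $A_\Gamma(\alpha,q)\neq0$. Its term of lowest degree is $m\,q^\nu$,
where
\[
\nu=\sum_{j\in S}\bigl(1+(g_j-1)n_j\bigr)
\]
and $m>0$ is the multiplicity of $\bar\alpha$ in $\g(\Gamma^\alpha)$.
\end{corollary}

The value of $\nu$ was conjectured by Hennecart
\cite[Conjecture 3.1]{hennecart}.

\begin{proof}
Consider a bracket of generators of total dimension $\alpha$, with $p_j\geq1$
letters at $j\in S$. Its degree is the sum of its modes plus
$\sum_{j\in S}(p_j+(g_j-1)n_j)$. So $\fL_{\alpha,r}=0$ for $r<\nu$. In degree
$\nu$ all modes are zero, and the only letter at $j\in S$ is a single copy of
$(j,n_j)$.

The relevant relations among zero modes are
$(\ad e_i)^ke_{(j,l),0}=0$ for real $i$ and $k>a_{ij}\min(k,l)$, together with
commutativity for non-adjacent imaginary vertices. The inequality is equivalent
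to $k>a_{ij}l$. These are the Serre relations of $\Gamma^\alpha$ in which each
vertex of $S$ occurs at most once. Thus $\dim\fL_{\alpha,\nu}=m$, and by
Theorem~\ref{loops} it remains to show that $m>0$.

We use Kac's theorem \cite{kac2}, which allows loops. The dimension vectors of
indecomposable representations are the non-negative vectors that can be moved,
by reflections at real vertices, to a real simple root or into the fundamental
region. That region consists of the non-zero $\beta\in\N^I$ with connected
support and $\sum_jc_{ij}\beta_j\leq0$ for all real $i$. For a loop-free quiver
these dimension vectors are the positive roots of its Kac-Moody algebra. This
settles the case $S=\emptyset$.

If $S\neq\emptyset$, then $\alpha$ can be moved to some $\beta$ in the
fundamental region, and $\beta$ has the same imaginary coordinates as $\alpha$.
Add one loop to $\Gamma^\alpha$ at each vertex of $S$. On vectors with these
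imaginary coordinates, passing from $\beta$ to $\bar\beta$ preserves the
support and the pairing with each real simple root. It therefore commutes with
the reflections and preserves the fundamental region. So the enlarged quiver
has an indecomposable representation of dimension $\bar\alpha$. The added loops
act on lines, so deleting them leaves it indecomposable. Hence $\bar\alpha$ is
a root of $\g(\Gamma^\alpha)$.
\end{proof}

\end{document}
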